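# Exact minimax limits and approximate message-passing for high-dimensional sparse regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimax risk of sparse linear regression is known up to constant factors, but its exact value has been found only when it tends to zero. We compute it in the regimes where it is comparable to the noise level. When the number of samples $N$ is proportional to the dimension $p$, we prove that the minimax risk over any $\ell_q$ ball, including the set of sparse vectors ($q=0$), converges to a single-letter formula. The covariates may be independent or form a time series. When the sparsity $s$ is $o(p)$ and $s\ln(p/s)/N\to\tau$, the limit for independent covariates is $\sigma^2(e^{2\tau}-1)$. We also show that the worst-case error of optimally tuned approximate message-passing equals the minimax risk precisely when $N/p$ is at least a critical value.

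## I. Introduction

Regression with more unknowns than samples is routine in medical imaging, genetic association studies and forecasting from large panels of time series. Estimation is possible there because the signal is exactly or approximately sparse. The standard measure of difficulty is the minimax risk, the smallest mean-square error that one estimator can guarantee for all such signals. When the signal is observed directly in Gaussian noise, Donoho and Johnstone [1] found this risk with its exact constant: it is the largest Bayes risk of a scalar channel.

For regression with a random design, the order of the risk has been known for over a decade [3], [4]. The constant is known when the risk vanishes [5], [6] and for Euclidean balls [7]. To our knowledge it has remained open in the two regimes where sparse estimation has an error of the order of the noise. In the first, the sample size, dimension and sparsity are proportional. In the second, the sparsity $s$ is sublinear and $N$ is of order $s\ln(p/s)$.

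We determine the constant in both. For the first we use the block interpolation of Tieplova, Lahiry and Barbier [8], which assigns one scalar channel to each group of covariates. It yields the Bayes risk of product priors, and hence a lower bound. The difficulty is the upper bound, because a worst-case prior may have dependent entries whose sizes grow arbitrarily fast with $p$. We show that a small fraction of the samples can be converted into a weak Gaussian side channel. With this channel available, every prior can be exchanged for one of finitely many product priors.

### A. Setting

Let $\mathbf x_\mu\in\mathbb R^p$ be the stationary solution of $\mathbf x_\mu=\mathbf A\mathbf x_{\mu-1}+\boldsymbol\xi_\mu$, with i.i.d. innovations $\boldsymbol\xi_\mu\sim\mathcal N(0,\mathbf I_p)$. Let $\boldsymbol\Phi$ have rows $\mathbf x_1,\dots,\mathbf x_N$. We observe $\boldsymbol\Phi$ and

$$\mathbf Y=p^{-1/2}\boldsymbol\Phi\boldsymbol\beta+\sigma\mathbf Z,\qquad \mathbf Z\sim\mathcal N(0,\mathbf I_N).$$

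Both $\mathbf A$ and $\sigma>0$ are known.

*Case 1: $\mathbf A=0$.* The design has i.i.d. standard Gaussian entries. This is the classical form of the problem.

*Case 2: $\mathbf A$ diagonal.* The indices are split into a fixed number $k$ of blocks $B_i$ of sizes $p_i$, with $p_i/p\to l_i>0$, and $A_{jj}=\lambda_i\in(-1,1)$ for $j\in B_i$. This is the model of [8], and it contains Case 1. The columns of $\boldsymbol\Phi$ are independent. Those in block $i$ have the Toeplitz covariance $\boldsymbol\Lambda_i$ with symbol

$$\delta_i(\theta)=(1-2\lambda_i\cos\theta+\lambda_i^2)^{-1}\in[1/4,\bar\delta],\qquad \bar\delta:=\max_i(1-|\lambda_i|)^{-2}.$$

For $q\ge0$ and $\varepsilon>0$, with the convention $|x|^0=1_{x\ne0}$, define

$$\Theta_p=\Big\{\boldsymbol\beta:\sum_j|\beta_j|^q\le\varepsilon p\Big\},\qquad \mathcal R_p=\inf_{\hat{\boldsymbol\beta}}\sup_{\boldsymbol\beta\in\Theta_p}\frac1p\,\mathbb E\|\hat{\boldsymbol\beta}(\mathbf Y,\boldsymbol\Phi)-\boldsymbol\beta\|^2 .$$

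The expectation is over the design and the noise. For $q=0$ we take $\varepsilon<1$. Then $\Theta_p$ consists of all vectors with at most $\varepsilon p$ nonzero entries, of any size.

### B. Related literature

Minimax rates were obtained in [3], [4], and rates for the Lasso with time-series covariates in [9]. Su and Candès [5] identified the sharp constant $2\sigma^2s\ln(p/s)/N$ when $s/p\to0$ and $s\ln p/N\to0$; see [6] for the expected loss. When $s\ln(p/s)/N\to\tau>0$, Verzelen [4] showed that the risk grows exponentially in $\tau$, with different constants in his upper and lower bounds.

In the proportional regime, Dicker [7] treated $q=2$. For sparse classes, exact worst-case errors are known for particular estimators: the Lasso [10], [11] and approximate message-passing (AMP) [12]. Wu and Verdú [13] proved that a fixed i.i.d. sparse source can be recovered stably as soon as $N/p$ exceeds its sparsity.

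The Bayesian formula for i.i.d. designs was predicted by Tanaka [14] and proved in [15], [16]. Adaptive interpolation was introduced in [17] and applied to correlated designs in [18] and [8]; see [19] for rotationally invariant designs. Proposition 2.1 below adapts Theorem 2.1 of [8] to block-dependent priors and a side channel, and its proof follows their interpolation. The new results are Theorems 2.1, 2.2 and 3.1.

We borrow several other ideas. The side channel is built from a debiased estimator as in [20]. Inequality (4.3) is a relative of the pinning lemma [21], and Lemma 4.4 is Topkis's comparison argument [22]. The lower bound in Theorem 2.2 adapts the all-or-nothing argument of Reeves, Xu and Zadik [23]. Its upper bound starts from the predictive densities of Yang and Barron [24].

### C. Notations and outline of the paper

We write $\mathbf v^{(i)}$ for the restriction of $\mathbf v$ to $B_i$, and $\varphi_v$ for the centered Gaussian density with covariance $v\mathbf I$. For an observation $\mathcal O$, we set

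$$\mathrm{mmse}(\boldsymbol\beta|\mathcal O)=p^{-1}\mathbb E\|\boldsymbol\beta-\mathbb E[\boldsymbol\beta|\mathcal O]\|^2.$$

Constants $C$ do not depend on $p$ and may change between lines. Newly introduced noises are independent of all earlier variables.

Section II states the main results, and Section III compares them with AMP. Section IV contains the proofs. The appendices collect facts about the design and prove the auxiliary lemmas.

## II. Main results

### A. Mutual information

For a finitely supported law $P$ on $\mathbb R$, let $I_P(r)=I(\beta;\sqrt r\beta+Z)$, where $\beta\sim P$ and $Z\sim\mathcal N(0,1)$. This function is concave, and $2I_P'(r)$ is the scalar minimum mean-square error $\mathrm{mmse}_P(r)$ [25]. For $E\ge0$ and $\mathbf E\in[0,\infty)^k$, put

$$\psi_P(E)=\sup_{r\ge0}\Big\{I_P(r)-\frac{rE}2\Big\},\qquad H(\mathbf E)=\frac c{2\pi}\int_0^\pi\ln\Big(1+\frac1{\sigma^2}\sum_il_i\delta_i(\theta)E_i\Big)d\theta .$$

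The replica symmetric potential of $\mathbf P=(P_1,\dots,P_k)$ is

$$i_{\rm RS}(\mathbf E)=H(\mathbf E)+\sum_il_i\,\psi_{P_i}(E_i).$$

It is continuous. Since $\psi_P$ vanishes beyond $\mathrm{Var}\,P$, its minimizers lie in $\prod_i[0,\mathrm{Var}\,P_i]$.

**Proposition 2.1 (Replica formula with block priors).** *Let $N/p\to c\in(0,\infty)$, and let $\boldsymbol\beta$ have independent entries with law $P_i$ on $B_i$. For $h\ge0$ and $\tilde{\mathbf Z}\sim\mathcal N(0,\mathbf I_p)$,*

$$i_p(h):=\frac1pI\big(\boldsymbol\beta;\mathbf Y,\sqrt h\boldsymbol\beta+\tilde{\mathbf Z}\,\big|\,\boldsymbol\Phi\big)\ \longrightarrow\ i(h):=\min_{\mathbf E}\Big\{i_{\rm RS}(\mathbf E)+\frac h2\sum_il_iE_i\Big\}.$$

### B. Minimax mean-square errors

Call $\mathbf P$ *admissible* if every $P_i$ is finitely supported and $\sum_il_i\int|x|^qdP_i\le\varepsilon$. Define

$$m(\mathbf P)=\min\Big\{\sum_il_iE_i:\ \mathbf E\text{ minimizes }i_{\rm RS}\Big\},\qquad \mathcal M(c,\sigma^2)=\sup_{\mathbf P\text{ admissible}}m(\mathbf P).$$

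**Theorem 2.1 (Minimax risk in the proportional regime).** *Consider Case 2 with $q\ge0$ and $N/p\to c\in(0,\infty)$. If $q=0$, assume $c>\varepsilon$. Then*

$$\lim_{p\to\infty}\mathcal R_p=\mathcal M(c,\sigma^2)<\infty .$$

**Remark 2.1.** If $q=0$ and $c\le\varepsilon$, then $\mathcal R_p\to\infty$. Indeed, Gaussian priors of growing variance on a fixed support $S$ of size $s=\lfloor\varepsilon p\rfloor$ give $\mathcal R_p=\infty$ if $s>N$. Otherwise they give

$$\mathcal R_p\ge\sigma^2\,\mathbb E\,\mathrm{Tr}(\boldsymbol\Phi_S^\intercal\boldsymbol\Phi_S)^{-1}\ge\frac{\sigma^2s}{\bar\delta(N-s+1)}.$$

The last step is Jensen's inequality, since each diagonal entry is the inverse squared distance from one column to the span of the others.

*Special case.* In Case 1, $m(P)$ is the smallest minimizer of $\frac c2\ln(1+E/\sigma^2)+\psi_P(E)$. The minimax risk is its supremum over finitely supported $P$ with $\int|x|^qdP\le\varepsilon$.

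For sublinear sparsity the answer is explicit.

**Theorem 2.2 (Minimax risk for sublinear sparsity).** *Consider Case 1, and let $\Theta_p$ be the set of vectors with at most $s$ nonzero entries. If $N\to\infty$, $s/p\to0$ and $s\ln(p/s)/N\to\tau\in(0,\infty)$, then*

$$\lim\mathcal R_p=\sigma^2\big(e^{2\tau}-1\big).$$

The first-order term $2\tau\sigma^2$ is the constant of [5]. The estimators behind both theorems are not claimed to run in polynomial time.

## III. Comparison with AMP

Take Case 1 and $q=0$. The scalar minimax risk of [1], [2] is $M=M(\varepsilon)=\sup_P\mathrm{mmse}_P(1)$, over admissible $P$. State evolution assigns to AMP with the best scalar denoiser the worst-case error $\sigma^2M/(c-M)$ when $c>M$, and an unbounded error otherwise [10], [12]. The next theorem says when no estimator can improve on this value.

**Theorem 3.1 (Optimality threshold).** *We have $M>\varepsilon$. There is $c_*(\varepsilon)\in(M,3]$ such that*

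$$\mathcal M(c,\sigma^2)=\frac{\sigma^2M}{c-M}\quad\text{for }c\ge c_*,\qquad\quad \mathcal M(c,\sigma^2)<\frac{\sigma^2M}{c-M}\quad\text{for }M<c<c_*.$$

There are therefore four phases.

- For $c\le\varepsilon$, no estimator has bounded risk.
- For $\varepsilon<c\le M$, the minimax risk is finite and the AMP value is not.
- For $M<c<c_*$, both are finite and they differ.
- For $c\ge c_*$, they agree.

## IV. Proofs

### A. Proof of the replica formula by the adaptive interpolation method

In this subsection $l_i$ stands for $p_i/p$. Set

$$\boldsymbol\Sigma(\mathbf E)=\sigma^2\mathbf I+\sum_il_iE_i\boldsymbol\Lambda_i,\qquad H_p(\mathbf E)=\frac1{2p}\ln\det\frac{\boldsymbol\Sigma(\mathbf E)}{\sigma^2},\qquad r_i(\mathbf E)=\frac2{l_i}\partial_iH_p(\mathbf E).$$

By Appendix A, $H_p$ is concave, $0\le r_i\le C$, $\partial_jr_i\le0$, and $H_p\to H$ locally uniformly. It therefore suffices to show that $i_p(h)=\min V_p+o(1)$, where

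$$V_p(\mathbf E)=H_p(\mathbf E)+\sum_il_i\big(\psi_{P_i}(E_i)+hE_i/2\big).$$

For $t\in[0,1]$ and $\mathbf R=(\mathbf R_1,\mathbf R_2)\in[0,\infty)^{2k}$, let $a=\sqrt{(1-t)/p}$ and $\boldsymbol\Sigma=\boldsymbol\Sigma(\mathbf R_2)$. Following [8], consider the observations

$$\mathbf Y_t=a\boldsymbol\Phi\boldsymbol\beta+\boldsymbol\Sigma^{1/2}\mathbf Z,\qquad \tilde{\mathbf Y}^{(i)}=\sqrt{h+R_{1,i}}\,\boldsymbol\beta^{(i)}+\tilde{\mathbf Z}^{(i)},$$

and put $F(t,\mathbf R)=p^{-1}I(\boldsymbol\beta;\mathbf Y_t,\tilde{\mathbf Y}|\boldsymbol\Phi)+H_p(\mathbf R_2)$. Then

$$F(0,0)=i_p(h),\qquad F(1,\mathbf R)=\sum_il_iI_{P_i}(h+R_{1,i})+H_p(\mathbf R_2).$$

Let $\mathbf b$ be a posterior sample and $\langle\cdot\rangle$ the posterior average. Given the observations, $\boldsymbol\beta$ and $\mathbf b$ are i.i.d. (the Nishimori identity). Define $\mathbf u(\mathbf b)=\boldsymbol\Sigma^{-1}(\mathbf Y_t-a\boldsymbol\Phi\mathbf b)$ and

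$$G_i=\frac{\mathbf u(\boldsymbol\beta)^\intercal\boldsymbol\Lambda_i\mathbf u(\mathbf b)}p,\qquad D_i=\frac{\|\boldsymbol\beta^{(i)}-\mathbf b^{(i)}\|^2}{2p_i},\qquad e_i=\mathbb E\langle D_i\rangle .$$

Thus $e_i$ is the MMSE per coordinate in block $i$. Since $\mathbf u(\boldsymbol\beta)=\boldsymbol\Sigma^{-1/2}\mathbf Z$ and $\mathbf u(\mathbf b)$ has the same law, $\mathbb E\langle G_i^2\rangle\le C$.

**Step 1.** We differentiate $F$.

**Lemma 4.1 (Derivatives).** *We have*

$$\partial_{R_{1,i}}F=\frac{l_i}2e_i,\qquad \partial_{R_{2,i}}F=\frac{l_i}2\mathbb E\langle G_i\rangle,\qquad \partial_tF=-\frac12\sum_il_i\,\mathbb E\langle G_iD_i\rangle .$$

*Proof.* The first formula is the I-MMSE relation [25]. Up to a constant, $pF$ is the differential entropy of $(\mathbf Y_t,\tilde{\mathbf Y})$ given $\boldsymbol\Phi$, and the score in $\mathbf Y_t$ is $-\langle\mathbf u\rangle$. The second formula is therefore de Bruijn's identity.

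For the third, differentiate the log-partition function at fixed noise, then exchange $\boldsymbol\beta$ and $\mathbf b$:

$$p\,\partial_aF=\mathbb E\langle\mathbf u(\mathbf b)^\intercal\boldsymbol\Phi(\boldsymbol\beta-\mathbf b)\rangle=\mathbb E\langle\mathbf u(\boldsymbol\beta)^\intercal\boldsymbol\Phi(\mathbf b-\boldsymbol\beta)\rangle=\mathbb E\big[\mathbf u(\boldsymbol\beta)^\intercal\boldsymbol\Phi\langle\mathbf b\rangle\big].$$

By Gaussian integration by parts, the contribution of column $j\in B_i$ is

$$-a\,\mathbb E\big\langle pG_i\,(\beta_j-b_j)(b_j-\langle b_j\rangle)\big\rangle=\frac a2\,\mathbb E\big\langle pG_i\,(\beta_j-b_j)^2\big\rangle,$$

where we symmetrized in $\boldsymbol\beta$ and $\mathbf b$. Sum over $j$ and use $da/dt=-1/(2pa)$. ∎

**Step 2.** The next lemma is proved in Appendix B.

**Lemma 4.2 (Concentration).** *For fixed $K$, uniformly in $t$ and in the other coordinates of $\mathbf R\in[0,K]^{2k}$,*

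$$\int_0^K\mathbb E\langle(D_i-e_i)^2\rangle\,dR_{1,i}\le Cp^{-1/4}.$$

**Step 3.** Fix $\eta\in(0,1)$, take $\mathbf R(0)$ uniform in $[\eta,2\eta]^{2k}$, and solve

$$\mathbf R_1'=\mathbf r_1,\qquad \mathbf R_2'=\mathbf e(t,\mathbf R).$$

Here $\mathbf r_1$ is either a constant vector $\mathbf r(\mathbf E)$ or the adaptive choice $\mathbf r(\mathbf e(t,\mathbf R))$. The vector field is bounded, nonnegative, continuous in $t$ and $\mathcal C^1$ in $\mathbf R$. The solution therefore exists and stays in a fixed box.

By data processing, each $e_j$ is nonincreasing in $R_{1,i}$ and nondecreasing in $R_{2,i}$. As $\partial_jr_i\le0$, the field has nonnegative divergence for both choices. By Liouville's formula, $\mathbf R(0)\mapsto\mathbf R(t)$ is a diffeomorphism onto its image with Jacobian at least $1$.

Along the path, Lemma 4.1 gives

$$\frac{dF}{dt}=\frac12\sum_il_ir_{1,i}e_i+\frac12\sum_il_i\,\mathbb E\langle G_i(e_i-D_i)\rangle .$$

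By Cauchy–Schwarz, a change of variables and Lemma 4.2, the last sum is $o(1)$ on average over $t$ and $\mathbf R(0)$. Moreover, $F$ is $C$-Lipschitz in $\mathbf R$. Hence

$$i_p(h)=\mathbb E_{\mathbf R(0)}\Big[\sum_il_iI_{P_i}\Big(h+\int_0^1r_{1,i}\Big)+H_p\Big(\int_0^1\mathbf e\Big)-\frac12\sum_il_i\int_0^1r_{1,i}e_i\Big]+O(\eta)+o(1).\tag{4.1}$$

**Step 4.** Put

$$U_p(\mathbf E)=H_p(\mathbf E)+\sum_il_i\Big[I_{P_i}(h+r_i(\mathbf E))-\frac{r_i(\mathbf E)E_i}2\Big].$$

For the upper bound, choose $\mathbf r_1=\mathbf r(\mathbf E)$ with $\mathbf E$ minimizing $V_p$. By concavity of $H_p$, the bracket in (4.1) is at most $U_p(\mathbf E)$. By the definition of $\psi_P$, we have $U_p(\mathbf E)\le V_p(\mathbf E)$.

For the lower bound, make the adaptive choice. By Jensen's inequality the bracket is at least $\int_0^1U_p(\mathbf e)\,dt$. Given any $\mathbf E$, set $E_i'=\mathrm{mmse}_{P_i}(h+r_i(\mathbf E))$. The supremum defining $\psi_{P_i}(E_i')$ is attained at $h+r_i(\mathbf E)$, so

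$$U_p(\mathbf E)=H_p(\mathbf E)+\nabla H_p(\mathbf E)\cdot(\mathbf E'-\mathbf E)+\sum_il_i\Big(\psi_{P_i}(E_i')+\frac{hE_i'}2\Big)\ge V_p(\mathbf E')\ge\min V_p .$$

Letting $p\to\infty$ and then $\eta\to0$ proves Proposition 2.1. ∎

### B. Proof of Theorem 2.1: the proportional regime

Write $\mathcal D=(\mathbf Y,\boldsymbol\Phi)$ and $\mathbf w_h=\boldsymbol\beta+\tilde{\mathbf Z}/\sqrt h$. For the product prior $\mathbf P$ we have

$$\mathrm{mmse}(\boldsymbol\beta|\mathcal D,\mathbf w_h)\le\frac2h\big(i_p(h)-i_p(0)\big)\le\mathrm{mmse}(\boldsymbol\beta|\mathcal D),\qquad \frac2h\big(i(h)-i(0)\big)\uparrow m(\mathbf P)\ \text{ as }h\downarrow0.\tag{4.2}$$

The inequalities follow from the I-MMSE relation. For the limit, the quotient is monotone because $i$ is concave, and inserting a minimizer of $i_{\rm RS}$ bounds it by $m(\mathbf P)$. It is at least $\sum_il_iE_i^h$, where $\mathbf E^h$ attains $i(h)$, and every limit point of $\mathbf E^h$ minimizes $i_{\rm RS}$.

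**Step 1: the lower bound.** Let $\mathbf P$ be supported in $[-L,L]$ and satisfy the moment constraint strictly. Then $\boldsymbol\beta\in\Theta_p$ with probability tending to one. Clipping a nearly minimax estimator to $[-L,L]^p$ gives $\mathrm{mmse}(\boldsymbol\beta|\mathcal D)\le\mathcal R_p+o(1)$. Thus

$$\liminf\mathcal R_p\ge\frac2h\big(i(h)-i(0)\big).$$

For a general admissible $\mathbf P$, apply this to the laws $P_i^t=(1-t)P_i+t\delta_0$. The difference $I_{P_i^t}-(1-t)I_{P_i}$ lies between $0$ and the binary entropy $h_{\rm b}(t)$, and $I_{P_i}$ is bounded. Hence the potentials converge uniformly as $t\to0$. Letting $h\to0$ and optimizing over $\mathbf P$ gives $\liminf\mathcal R_p\ge\mathcal M(c,\sigma^2)$.

Finiteness of $\mathcal M$ now follows from the next lemma, proved in Appendix C.

**Lemma 4.3 (Pilot estimator).** *In the setting of Theorem 2.1, let $n/p\to c_0>0$, with $c_0>\varepsilon$ if $q=0$. In the setting of Theorem 2.2, let $n/N\to\eta>0$. In either case there is an estimator $\tilde{\boldsymbol\beta}$, based on the first $n$ samples, with $\sup_{\Theta_p}\mathbb E\|\tilde{\boldsymbol\beta}-\boldsymbol\beta\|^4\le Cp^2$ for large $p$.*

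**Step 2: continuity of the formula.** The value $m(\mathbf P)$ can jump as $c$ or $\sigma$ varies, but scaling rules out such jumps for the supremum.

**Lemma 4.4 (Comparison).** *Fix $\mathbf P$. Let $(H,i_{\rm RS})$ and $(\hat H,\hat i_{\rm RS})$ correspond to two values of $(c,\sigma^2)$, and let $\mathbf E,\hat{\mathbf E}$ minimize the respective potentials. If $H-\hat H$ is strictly increasing in each coordinate on the box $[0,\mathbf E]$, then $\mathbf E\le\hat{\mathbf E}$ coordinatewise.*

*Proof.* The mixed second derivatives of $\hat H$ are negative, so $\hat i_{\rm RS}$ is submodular. Using the minimality of both vectors,

$$0\le\hat i_{\rm RS}(\mathbf E\vee\hat{\mathbf E})-\hat i_{\rm RS}(\hat{\mathbf E})\le\hat i_{\rm RS}(\mathbf E)-\hat i_{\rm RS}(\mathbf E\wedge\hat{\mathbf E})\le(H-\hat H)(\mathbf E\wedge\hat{\mathbf E})-(H-\hat H)(\mathbf E).$$

This forces $\mathbf E\wedge\hat{\mathbf E}=\mathbf E$. ∎

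**Lemma 4.5 (Continuity).** *For $t\ge1$, $\mathcal M(c,t\sigma^2)\le t\,\mathcal M(c,\sigma^2)$. Moreover, $\limsup_{c_1\uparrow c}\mathcal M(c_1,\sigma^2)\le\mathcal M(c,\sigma^2)$.*

*Proof.* Dividing the signal and the noise by $\sqrt t$ divides $m$ by $t$ and preserves admissibility. This gives the first claim.

By Step 1 and Lemma 4.3, $\mathcal M(c_1,\sigma^2)\le K$ for some $K$ and all $c_1$ near $c$. Put

$$\hat\sigma^2=\sigma^2+2(c/c_1-1)(\sigma^2+\bar\delta K).$$

Then $c_1/(\sigma^2+x)>c/(\hat\sigma^2+x)$ for $0\le x\le\bar\delta K$. So Lemma 4.4 applies to the pairs $(c_1,\sigma^2)$ and $(c,\hat\sigma^2)$, with $\mathbf E$ attaining $m(\mathbf P)$. It gives

$$\mathcal M(c_1,\sigma^2)\le\mathcal M(c,\hat\sigma^2)\le(\hat\sigma^2/\sigma^2)\,\mathcal M(c,\sigma^2).\qquad∎$$

**Step 3: building a side channel.** Fix $c_1\in(0,c)$, with $c_1>\varepsilon$ if $q=0$. Let $\mathcal D_1$ denote the first $N_1=\lfloor c_1p\rfloor$ samples.

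**Lemma 4.6 (A weak side channel is free).** *For every $\gamma>0$ there is $h>0$ such that, for large $p$ and every finitely supported prior on $\Theta_p$,*

$$\mathrm{mmse}(\boldsymbol\beta|\mathcal D)\le\mathrm{mmse}(\boldsymbol\beta|\mathcal D_1,\mathbf w_h)+\gamma .$$

*Proof.* Compute the pilot $\tilde{\boldsymbol\beta}$ from $\mathcal D_1$. Put $\boldsymbol\Delta=\boldsymbol\beta-\tilde{\boldsymbol\beta}$, $\Omega=\{\|\boldsymbol\Delta\|\le K\sqrt p\}$ and $n=N-N_1$. For $\mu>N_1$ the data determine the innovation $\boldsymbol\xi_\mu$ and the residual

$$\varrho_\mu=Y_\mu-\mathbf x_\mu^\intercal\tilde{\boldsymbol\beta}/\sqrt p=\mathbf x_\mu^\intercal\boldsymbol\Delta/\sqrt p+\sigma Z_\mu.$$

With $\mathbf g\sim\mathcal N(0,\mathbf I_p)$, define

$$v=\frac p{n^2}\sum_{\mu>N_1}\varrho_\mu^2,\qquad \hat{\mathbf w}=\tilde{\boldsymbol\beta}+\frac{\sqrt p}n\sum_{\mu>N_1}\varrho_\mu\boldsymbol\xi_\mu+(1/h-v)_+^{1/2}\,\mathbf g .$$

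Condition on $(\boldsymbol\beta,\mathcal D_1)$. Let $\boldsymbol\Pi$ project onto the span of the $k$ block components of $\boldsymbol\Delta$. This span contains every $\mathbf A^j\boldsymbol\Delta$, so the residuals depend on the new innovations only through $\boldsymbol\Pi\boldsymbol\xi_\mu$. Condition also on these projections and on $\mathbf Z$. If $hv\le1/2$, then

$$\hat{\mathbf w}-\boldsymbol\beta\sim\mathcal N(\mathbf a,\ \mathbf I/h-v\boldsymbol\Pi),\qquad \mathbf a=\frac{\sqrt p}n\sum_{\mu>N_1}\Big(\varrho_\mu\boldsymbol\Pi\boldsymbol\xi_\mu-\frac{\boldsymbol\Delta}{\sqrt p}\Big).$$

Its Kullback–Leibler divergence from $\mathcal N(0,\mathbf I/h)$ is at most $(h\|\mathbf a\|^2+kh^2v^2)/2$. By Pinsker's inequality the total variation distance is at most $\sqrt h\|\mathbf a\|+2\sqrt k\,hv$. This bound holds trivially when $hv>1/2$.

Given $(\boldsymbol\beta,\mathcal D_1)$, the summands of $\mathbf a$ are martingale differences. Gaussian fourth moments give $\mathbb E\varrho_\mu^2\|\boldsymbol\Pi\boldsymbol\xi_\mu\|^2\le(k+2)\mathbb E\varrho_\mu^2$, and hence $\mathbb E\|\mathbf a\|^2\le(k+2)\mathbb Ev$. Unrolling the autoregression gives

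$$\sum_{\mu>N_1}\mathbb E[\varrho_\mu^2\,|\,\boldsymbol\beta,\mathcal D_1]\le n\sigma^2+C\big(n+\|\mathbf x_{N_1}\|^2\big)\|\boldsymbol\Delta\|^2/p .$$

Since $n$ is of order $p$, we get $\mathbb E[v1_\Omega]\le C_K$. Restricted to $\Omega$, the laws of $(\boldsymbol\beta,\mathcal D_1,\hat{\mathbf w})$ and $(\boldsymbol\beta,\mathcal D_1,\mathbf w_h)$ are therefore within $C_K\sqrt h$ in total variation, for $h\le1$.

Now evaluate the function $\mathbb E[\boldsymbol\beta|\mathcal D_1,\mathbf w_h=\cdot\,]$ at $\hat{\mathbf w}$, and project the result onto the ball of radius $K\sqrt p$ around $\tilde{\boldsymbol\beta}$. On $\Omega$, the projection does not increase the loss and bounds it by $4K^2p$. Off $\Omega$ the loss is at most $4\|\boldsymbol\Delta\|^2$. By Lemma 4.3,

$$\mathrm{mmse}(\boldsymbol\beta|\mathcal D)\le\mathrm{mmse}(\boldsymbol\beta|\mathcal D_1,\mathbf w_h)+C_K\sqrt h+C/K^2 .$$

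Choose $K$ large and then $h$ small. ∎

**Step 4: reduction to product priors.**

**Lemma 4.7 (Product priors are least favorable).** *For every $h>0$, with the supremum taken over finitely supported priors $\pi$ on $\Theta_p$,*

$$\limsup_{p\to\infty}\ \sup_\pi\ \mathrm{mmse}(\boldsymbol\beta|\mathcal D_1,\mathbf w_{2h})\le\mathcal M(c_1,\sigma^2).$$

*Proof.* The Bayes risk is concave in $\pi$ and invariant under permutations within blocks. We may thus assume that $\pi$ is invariant under them.

The channel $\mathbf w_{2h}$ is equivalent to two copies $\mathbf w,\mathbf w'$ of $\mathbf w_h$ with independent noises. Let $\mathcal O=(\mathcal D_1,\mathbf w)$, and let $J$ be any variable generated without using the noise in $\mathbf w'$. The I-MMSE relation and the chain rule give

$$\frac{hp}2\mathrm{mmse}(\boldsymbol\beta|\mathcal O,\mathbf w')\le I(\boldsymbol\beta;\mathbf w'|\mathcal O)\le I(\boldsymbol\beta;J|\mathcal O)+\frac{hp}2\mathrm{mmse}(\boldsymbol\beta|\mathcal O,J).\tag{4.3}$$

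We construct a $J$ that carries little information but turns the problem into one with a product prior. Fix $\nu>0$ and an integer $L\ge2/\sqrt h$.

*Replacing the large entries.* Draw $U$ uniformly in $[L,2L]$ and let $S=\{j:|\beta_j|>U\}$. With $\zeta_j$ i.i.d. $\mathcal N(0,L)$, set $\beta_j^\circ=\zeta_j$ for $j\in S$ and $\beta_j^\circ=\beta_j$ otherwise.

*Rounding.* Let $t_j$ be $\beta_j^\circ$ rounded toward zero to a multiple of $1/L$, except that $t_j=0$ if $j\in S$ and $|\zeta_j|>L$. Then $|t_j|\le\min(|\beta_j|,2L)$, so $\mathbf t\in\Theta_p$. Also $\mathbb E(\beta^\circ_j-t_j)^2\le C/L$, and the $t_j$ lie in an alphabet of at most $5L^2$ letters.

Let $T_i$ be the empirical law of $\mathbf t^{(i)}$. Define $P_i$ by rounding the mass of each nonzero letter down to a multiple of $L^{-5}$ and giving the remainder to $0$. The random tuple $\mathbf P$ lies in a finite set that does not depend on $p$. For large $p$, every value it takes is therefore admissible.

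*Coupling.* Given $(T_i)$, the vector $\mathbf t$ is uniform among the vectors with these empirical laws. Such a vector can be produced by drawing $\boldsymbol\beta'$ from the product prior $\mathbf P$ and moving to a uniformly chosen nearest vector, in Hamming distance, with empirical laws $(T_i)$. On average this changes at most $(5L^{-3}+o(1))p$ entries, each by at most $4L$. Draw $\boldsymbol\beta'$ given $\mathbf t$ from this coupling. Then $\boldsymbol\beta'$ has the product law given $\mathbf P$, and for large $p$,

$$\mathbb E\|\boldsymbol\beta^\circ-\boldsymbol\beta'\|^2\le Cp/L.$$

With $\mathbf Z'\sim\mathcal N(0,\mathbf I_p)$, set

$$\mathbf d_1=\boldsymbol\beta-\boldsymbol\beta^\circ,\qquad \mathbf d_2=\boldsymbol\beta^\circ-\boldsymbol\beta'+\sqrt\nu\,\mathbf Z',\qquad J=(U,S,\mathbf d_1,\mathbf P,\mathbf d_2).$$

*The information in $J$.* Observing a random vector $\mathbf a$ in fresh Gaussian noise of variance $v$ yields at most $\mathbb E\|\mathbf a\|^2/(2v)$ nats. We apply the chain rule to the components of $J$.

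- The variable $U$ contributes nothing.
- The indicators of $|\beta_j|>U$ and $|w_j|>U$ differ with probability at most $1/(L\sqrt h)$. So $S$ contributes at most $p\,h_{\rm b}(1/(L\sqrt h))$.
- The vector $\mathbf d_1$ vanishes off $S$, and on $S$ we have $\mathbf d_1-\mathbf w=(\boldsymbol\beta-\mathbf w)-\boldsymbol\zeta$. It contributes at most $p/(2hL)$.
- The tuple $\mathbf P$ contributes at most a constant depending on $L$.
- The vector $\mathbf d_2$ contributes at most $Cp/(L\nu)$.

Consequently,

$$\lim_{L\to\infty}\limsup_{p\to\infty}\sup_\pi\frac1pI(\boldsymbol\beta;J|\mathcal O)=0.\tag{4.4}$$

*The risk given $J$.* Let $\mathbf d=\mathbf d_1+\mathbf d_2=\boldsymbol\beta-\boldsymbol\beta'+\sqrt\nu\mathbf Z'$. Keeping only the first $N_1$ rows of $\mathbf Y$ and $\boldsymbol\Phi$, we can compute

$$\begin{pmatrix}\mathbf Y\\ \mathbf w\end{pmatrix}-\boldsymbol\Gamma\mathbf d=\boldsymbol\Gamma\boldsymbol\beta'+\begin{pmatrix}\sigma\mathbf Z\\ \tilde{\mathbf Z}/\sqrt h\end{pmatrix}-\sqrt\nu\,\boldsymbol\Gamma\mathbf Z',\qquad \boldsymbol\Gamma=\begin{pmatrix}\boldsymbol\Phi/\sqrt p\\ \mathbf I_p\end{pmatrix}.$$

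The pair $(\boldsymbol\beta',\mathbf P)$ is independent of $(\boldsymbol\Phi,\mathbf Z,\tilde{\mathbf Z},\mathbf Z')$. For a constant $C_0$, the event $\|\boldsymbol\Gamma\|^2\le C_0$ has probability tending to one. On it we can add Gaussian noise so that the total noise covariance becomes

$$\mathrm{diag}\big((\sigma^2+C_0\nu)\mathbf I,\ (1/h+C_0\nu)\mathbf I\big).$$

This is the model of Proposition 2.1 for $\boldsymbol\beta'$, with a side channel of positive strength. Off the event we estimate $\boldsymbol\beta'$ by $0$, with loss at most $4L^2p$.

Since $\mathbf P$ takes finitely many admissible values, (4.2) gives $\mathrm{mmse}(\boldsymbol\beta'|\mathcal O,J)\le\mathcal M(c_1,\sigma^2+C_0\nu)+o(1)$, uniformly in $\pi$. As $\boldsymbol\beta=\boldsymbol\beta'+\mathbf d-\sqrt\nu\mathbf Z'$,

$$\mathrm{mmse}(\boldsymbol\beta|\mathcal O,J)^{1/2}\le\mathcal M(c_1,\sigma^2+C_0\nu)^{1/2}+\sqrt\nu+o(1).$$

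Insert this and (4.4) into (4.3). Let $p\to\infty$, then $L\to\infty$, and finally $\nu\to0$ using Lemma 4.5. ∎

By Appendix D, $\mathcal R_p$ is the supremum of the Bayes risks of finitely supported priors on $\Theta_p$. Lemmas 4.6 and 4.7 thus give $\limsup\mathcal R_p\le\mathcal M(c_1,\sigma^2)$. Letting $c_1\uparrow c$ and using Lemma 4.5 completes the proof of Theorem 2.1. ∎

### C. Proof of Theorem 2.2: sublinear sparsity

By scaling take $\sigma=1$, and put $\mathbf b_0=\boldsymbol\beta/\sqrt p$. A sample is then $y=\mathbf x^\intercal\mathbf b_0+z$, and the loss is $\|\hat{\mathbf b}-\mathbf b_0\|^2$. The hypotheses imply $s=o(N)$.

**Step 1: the lower bound.** Fix $0<\rho<e^{2\tau}-1$ and $\eta>0$ with $(1+\eta)\ln(1+\rho)<2\tau$. Let $\mathbf b_0=\sqrt{\rho/s}\,\mathbf 1_S$, with $S$ uniform among the sets of size $s$. Consider $n=\lfloor(1+\eta)N\rfloor$ samples.

The density $f(\mathbf Y|\boldsymbol\Phi)$ is an average over an independent copy $S'$ of $S$. Integrating out the columns outside $S$ gives

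$$\mathbb E\big[f(\mathbf Y|\boldsymbol\Phi)\,\big|\,S,\boldsymbol\Phi_S,\mathbf Y\big]=\sum_{T\subset S}\mathbb P(S'\cap S=T\,|\,S)\ \varphi_{v_T}\big(\mathbf Y-\sqrt{\rho/s}\,\boldsymbol\Phi\mathbf 1_T\big),$$

where $v_T=1+\rho(1-|T|/s)$. The probability is at most $(s/p)^{|T|}$. The argument of $\varphi_{v_T}$ has law $\mathcal N(0,v_T\mathbf I_n)$, so its squared norm is $v_T$ times a $\chi^2_n$ variable. The largest deviation from $n$ among these $2^s$ variables has mean $O(\sqrt{ns}+s)=o(N)$. Jensen's inequality now yields

$$I(\mathbf b_0;\mathbf Y|\boldsymbol\Phi)\ge\min_{0\le j\le s}\Big\{j\ln\frac ps+\frac n2\ln\big(1+\rho(1-j/s)\big)\Big\}-o(N)=\frac n2\ln(1+\rho)-o(N).$$

The equality holds because the expression is concave in $j$ and is smaller at $j=0$ than at $j=s$.

Let $e_\mu\le\rho$ be the Bayes risk after $\mu$ samples; it is nonincreasing in $\mu$. The next sample adds at most $\frac12\ln(1+e_\mu)$ nats. Therefore

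$$I(\mathbf b_0;\mathbf Y|\boldsymbol\Phi)\le\frac N2\ln(1+\rho)+\frac{n-N}2\ln(1+e_N).$$

Hence $e_N\to\rho$, and $\liminf\mathcal R_p\ge e^{2\tau}-1$.

**Step 2: from a density to a short list.** For a conditional density $g(y|\mathbf x)$, let

$$\mathcal K(\mathbf b,g)=\mathbb E\ln\frac{\varphi_1(z)}{g(\mathbf x^\intercal\mathbf b+z\,|\,\mathbf x)}.$$

**Lemma 4.8 (Dimension-free covering).** *For $K,t,\eta>0$ there is $C=C(K,t,\eta)$ with the following property. In any dimension, for any $g$ and any ball $\mathcal B$ of radius $K$, the set $\{\mathbf b\in\mathcal B:\mathcal K(\mathbf b,g)\le t\}$ is covered by $C$ balls of squared radius $e^{2t}-1+\eta$ with centers in $\mathcal B$.*

*Proof.* By translation, center $\mathcal B$ at $0$. Put $R^2=e^{2t}-1+\eta/2$. Pick points $\mathbf b_1,\mathbf b_2,\dots$ of the set, each at distance $R_j>R$ from the span of its predecessors, for as long as possible. If the process stops after $n$ steps, a $\sqrt{\eta/2}$-net of $\mathcal B\cap\mathrm{span}(\mathbf b_1,\dots,\mathbf b_n)$ provides the centers, by Pythagoras' theorem. It remains to bound $n$.

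By Gram–Schmidt, $\mathbf x^\intercal\mathbf b_j=u_j+R_j\xi_j$, where the $\xi_j$ are i.i.d. standard Gaussians and $u_j$ depends only on $\xi_1,\dots,\xi_{j-1}$. Define the random densities

$$f(y)=\frac1n\sum_j\varphi_1(y-u_j-R_j\xi_j),\qquad \bar f(y)=\frac1n\sum_j\varphi_{1+R_j^2}(y-u_j).$$

Cross-entropy is at least entropy, so

$$t\ge\frac1n\sum_j\mathcal K(\mathbf b_j,g)\ge-\mathbb E\!\int f\ln f-\frac12\ln(2\pi e).$$

By concavity of entropy, $-\int\bar f\ln\bar f\ge\frac12\ln(2\pi e(1+R^2))$.

For each $y$, the difference $f(y)-\bar f(y)$ is an average of martingale differences bounded by $1$, so its second moment is at most $1/n$. Also $\mathbb Ef(y)=\mathbb E\bar f(y)\le e^{-y^2/(2+2K^2)}$. On $[0,1]$ the function $-x\ln x$ is $\frac12$-Hölder and at most $\sqrt x$. Thus

$$\mathbb E\!\int|f\ln f-\bar f\ln\bar f|\le C\int\min\big(n^{-1/4},e^{-y^2/(4+4K^2)}\big)\,dy,$$

which tends to $0$ as $n\to\infty$. Since $t<\frac12\ln(1+R^2)$, this bounds $n$ in terms of $K,t,\eta$. ∎

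**Step 3: the upper bound.** Fix $\eta<1/3$. Split the samples into three groups of sizes $n_0=\lfloor\eta N\rfloor$, $n=N-2n_0$ and $n_0$. The first gives the pilot $\tilde{\mathbf b}$ of Lemma 4.3. Let $\mathcal B$ be the ball of radius $K$ around it. Condition on the first group, and suppose that $\mathbf b_0\in\mathcal B$. All estimates below are uniform in $\mathbf b_0$.

Take a $\gamma$-net $\mathcal S$ of the $s$-sparse vectors in $\mathcal B$, with $\gamma\to0$ so slowly that

$$\ln|\mathcal S|\le\ln\binom ps+s\ln(3K/\gamma)=(\tau+o(1))N.$$

Let $g_\mu$ be the Bayes predictive density for the $\mu$-th sample of the second group, under the uniform prior on $\mathcal S$. Put $\ell_\mu=\ln[\varphi_1(z_\mu)/g_\mu(y_\mu|\mathbf x_\mu)]$. The product of the predictive densities is the average likelihood over $\mathcal S$. Keeping only the net point nearest to $\mathbf b_0$ shows that $\sum_\mu\ell_\mu\le(\tau+o(1))N$ with probability tending to one.

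Given the past, $\ell_\mu$ has mean $\mathcal K(\mathbf b_0,g_\mu)$. By Jensen's inequality it lies between $-z_\mu^2/2$ and the posterior average of $(y_\mu-\mathbf x_\mu^\intercal\mathbf b)^2/2$, so its second moment is at most $C_K$. By Chebyshev's inequality, with probability tending to one,

$$\min_\mu\mathcal K(\mathbf b_0,g_\mu)\le t:=\tau/(1-3\eta).$$

Applying Lemma 4.8 to every $g_\mu$ produces a list of $O(N)$ points of $\mathcal B$. On the event above, one of them is within squared distance $e^{2t}-1+\eta$ of $\mathbf b_0$.

Select the point of the list with the smallest residual sum of squares on the third group. For each $\mathbf b$ this sum is $1+\|\mathbf b-\mathbf b_0\|^2$ times a $\chi^2_{n_0}$ variable. By a union bound, the selected point has loss at most $e^{2t}-1+\eta+o(1)$ with probability tending to one.

The loss never exceeds $4K^2$ when $\mathbf b_0\in\mathcal B$. Otherwise it is at most $4\|\tilde{\mathbf b}-\mathbf b_0\|^2$. Hence

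$$\limsup\mathcal R_p\le e^{2t}-1+\eta+C_\eta/K^2.$$

Let $K\to\infty$ and then $\eta\to0$. ∎

### D. Proof of Theorem 3.1: the optimality threshold

The function $M(\cdot)$ is concave because $\mathrm{mmse}_P(1)$ is concave in $P$. It satisfies $M(1)=1$, and $M(\varepsilon)\sim2\varepsilon\ln(1/\varepsilon)$ as $\varepsilon\to0$ [2]. Hence $M(\varepsilon)>\varepsilon$ on $(0,1)$.

For $q=0$, all dilations preserve admissibility. Thus $\mathcal M(c,\sigma^2)=\sigma^2\mathcal M(c,1)$, and $r\,\mathrm{mmse}_P(r)\le M$ for all $r$.

*Upper bound.* Let $E$ minimize $i_{\rm RS}$, and put $r=c/(\sigma^2+E)$ and $E'=\mathrm{mmse}_P(r)$. Then $\psi_P(E)\ge\psi_P(E')+r(E'-E)/2$. By strict concavity, $H(E')<H(E)+r(E'-E)/2$ unless $E'=E$. Minimality therefore forces

$$E=\mathrm{mmse}_P\big(c/(\sigma^2+E)\big).\tag{4.5}$$

So $cE/(\sigma^2+E)\le M$, which means $E\le\sigma^2M/(c-M)$ when $c>M$.

*Equality for $c>3$.* Equation (4.5) reads $\phi(r)=c$, where $\phi(r)=r(\sigma^2+\mathrm{mmse}_P(r))$. For the scalar channel $y=\sqrt r\beta+Z$, we have $\mathrm{mmse}_P'(r)=-\mathbb E\,\mathrm{Var}(\beta|y)^2$ [26]. Hence

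$$r\phi'(r)=\phi(r)-\mathbb E\,\mathrm{Var}(Z|y)^2\ge\phi(r)-\mathbb EZ^4=\phi(r)-3.$$

If $c>3$, then $\phi'>0$ at every solution, so the solution is unique. For $\sigma^2=c-\mathrm{mmse}_P(1)$ it is $r=1$. This gives $\mathcal M(c,1)\ge\mathrm{mmse}_P(1)/(c-\mathrm{mmse}_P(1))$, and we take the supremum over $P$.

*The threshold.* For $c>M$, let $\omega(c)=\mathcal M(c,c-M)/M\le1$ be the ratio of the minimax risk to the AMP value. With $\sigma^2=c-M$, all minimizers lie in $[0,M]$. For $x<M$, the derivative $2H'(x)=c/(c-M+x)$ is strictly decreasing in $c$. By Lemma 4.4, $\omega$ is nondecreasing.

By Theorem 2.1, $\mathcal M(\cdot,1)$ is nonincreasing, and it is finite at $M>\varepsilon$. So $\omega(c)\to0$ as $c\downarrow M$. It follows that $c_*=\inf\{c:\omega(c)=1\}$ lies in $(M,3]$. Equality holds at $c_*$ itself because $\mathcal M(\cdot,1)$ is nonincreasing. ∎

## References

[1] D. Donoho, I. Johnstone. Minimax risk over $\ell_p$-balls for $\ell_q$-error. *Probab. Theory Relat. Fields*, 1994.

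[2] D. Donoho, I. Johnstone, J. Hoch, A. Stern. Maximum entropy and the nearly black object. *J. R. Stat. Soc. B*, 1992.

[3] G. Raskutti, M. Wainwright, B. Yu. Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls. *IEEE Trans. Inf. Theory*, 2011.

[4] N. Verzelen. Minimax risks for sparse regressions: ultra-high dimensional phenomenons. *Electron. J. Stat.*, 2012.

[5] W. Su, E. Candès. SLOPE is adaptive to unknown sparsity and asymptotically minimax. *Ann. Statist.*, 2016.

[6] Y. Guo, S. Ghosh, H. Weng, A. Maleki. A note on the minimax risk of sparse linear regression. Preprint, 2024.

[7] L. Dicker. Ridge regression and asymptotic minimax estimation over spheres of growing dimension. *Bernoulli*, 2016.

[8] D. Tieplova, S. Lahiry, J. Barbier. Information-theoretic limits and vector approximate message-passing for high-dimensional time series. arXiv:2501.13625.

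[9] S. Basu, G. Michailidis. Regularized estimation in sparse high-dimensional time series models. *Ann. Statist.*, 2015.

[10] D. Donoho, A. Maleki, A. Montanari. The noise-sensitivity phase transition in compressed sensing. *IEEE Trans. Inf. Theory*, 2011.

[11] D. Donoho, I. Johnstone, A. Maleki, A. Montanari. Compressed sensing over $\ell_p$-balls: minimax mean square error. *ISIT*, 2011.

[12] D. Donoho, I. Johnstone, A. Montanari. Accurate prediction of phase transitions in compressed sensing via a connection to minimax denoising. *IEEE Trans. Inf. Theory*, 2013.

[13] Y. Wu, S. Verdú. Optimal phase transitions in compressed sensing. *IEEE Trans. Inf. Theory*, 2012.

[14] T. Tanaka. A statistical-mechanics approach to large-system analysis of CDMA multiuser detectors. *IEEE Trans. Inf. Theory*, 2002.

[15] G. Reeves, H. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Trans. Inf. Theory*, 2019.

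[16] J. Barbier, N. Macris, M. Dia, F. Krzakala. Mutual information and optimality of approximate message-passing in random linear estimation. *IEEE Trans. Inf. Theory*, 2020.

[17] J. Barbier, N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Relat. Fields*, 2019.

[18] J. Barbier, N. Macris, A. Maillard, F. Krzakala. The mutual information in random linear estimation beyond i.i.d. matrices. *ISIT*, 2018.

[19] Y. Li, Z. Fan, S. Sen, Y. Wu. Random linear estimation with rotationally-invariant designs: asymptotics at high temperature. arXiv:2212.10624.

[20] A. Javanmard, A. Montanari. Confidence intervals and hypothesis testing for high-dimensional regression. *J. Mach. Learn. Res.*, 2014.

[21] A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.*, 2008.

[22] D. Topkis. Minimizing a submodular function on a lattice. *Oper. Res.*, 1978.

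[23] G. Reeves, J. Xu, I. Zadik. The all-or-nothing phenomenon in sparse linear regression. *COLT*, 2019.

[24] Y. Yang, A. Barron. Information-theoretic determination of minimax rates of convergence. *Ann. Statist.*, 1999.

[25] D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inf. Theory*, 2005.

[26] M. Payaró, D. Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Trans. Inf. Theory*, 2009.

[27] U. Grenander, G. Szegő. *Toeplitz Forms and Their Applications*. 1958.

[28] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. 2013.

## Appendix A. Kac–Murdock–Szegő matrices

We use two facts about an $N\times N$ Toeplitz matrix with a positive, continuous, even symbol $f$ [27]. Its eigenvalues lie in the range of $f$, and $N^{-1}\ln\det$ converges to $\pi^{-1}\int_0^\pi\ln f$.

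The first fact gives $\frac14\mathbf I\preceq\boldsymbol\Lambda_i\preceq\bar\delta\mathbf I$. By the usual bound for Gaussian matrices, $\|\boldsymbol\Phi\|/\sqrt p$ then has bounded moments when $N=O(p)$, and it is bounded with probability tending to one.

With $\boldsymbol\Sigma=\boldsymbol\Sigma(\mathbf E)$, differentiation gives

$$r_i=\frac1p\mathrm{Tr}(\boldsymbol\Lambda_i\boldsymbol\Sigma^{-1})\in[0,C],\qquad \partial_jr_i=-\frac{l_j}p\mathrm{Tr}(\boldsymbol\Lambda_i\boldsymbol\Sigma^{-1}\boldsymbol\Lambda_j\boldsymbol\Sigma^{-1})\le0.$$

The function $H_p$ is concave because $\ln\det$ is. The matrix $\boldsymbol\Sigma(\mathbf E)$ is Toeplitz, so the second fact gives $H_p\to H$. The gradient bound makes this convergence locally uniform.

## Appendix B. Concentration of the free energy and proof of Lemma 4.2

Write $R=R_{1,i}$. For $\gamma\in(0,1]$, consider an extra observation $\mathbf o=\sqrt\gamma\boldsymbol\beta^{(i)}+\mathbf g'$ with standard Gaussian noise. Adding it amounts to raising $R$ by $\gamma$.

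With or without $\mathbf o$, the whitened observations have the form $\boldsymbol\Gamma\boldsymbol\beta+\mathbf g$. Here $\mathbf g$ is standard Gaussian of dimension $O(p)$, and $\|\boldsymbol\Gamma\|$ has bounded moments. The information density is

$$\mathcal I=\Big[\mathbf g^\intercal\boldsymbol\Gamma\boldsymbol\beta+\tfrac12\|\boldsymbol\Gamma\boldsymbol\beta\|^2\Big]-\ln\sum_{\mathbf b}\mathbf P(\mathbf b)\,e^{(\mathbf g+\boldsymbol\Gamma\boldsymbol\beta)^\intercal\boldsymbol\Gamma\mathbf b-\|\boldsymbol\Gamma\mathbf b\|^2/2}.$$

Its gradients in $\mathbf g$ and $\boldsymbol\Gamma$ are

$$\boldsymbol\Gamma\langle\boldsymbol\beta-\mathbf b\rangle\qquad\text{and}\qquad\big\langle(\mathbf g+\boldsymbol\Gamma(\boldsymbol\beta-\mathbf b))(\boldsymbol\beta-\mathbf b)^\intercal\big\rangle.$$

The matrix $\boldsymbol\Gamma$ is a $C/\sqrt p$-Lipschitz function of the standard Gaussians that generate $\boldsymbol\Phi$. The Gaussian Poincaré inequality therefore gives $\mathrm{Var}(\mathcal I|\boldsymbol\beta)\le Cp$.

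On a cube containing the support of the prior, $\mathbb E[\mathcal I|\boldsymbol\beta]$ is a difference of two convex functions with gradients of norm at most $C\sqrt p$. A convex function $f$ of independent variables in a fixed bounded interval satisfies $\mathrm{Var}f\le C\,\mathbb E\|\nabla f\|^2$ [28, Ch. 3]. Thus $\mathrm{Var}\,\mathcal I\le Cp$.

Let $\mathcal I$ and $\mathcal I'$ be the information densities without and with $\mathbf o$. Brackets refer to the posterior without $\mathbf o$. Put $\boldsymbol\Delta=\boldsymbol\beta^{(i)}-\langle\mathbf b^{(i)}\rangle$. Then

$$\mathcal I'-\mathcal I=\frac\gamma2\|\boldsymbol\Delta\|^2+\sqrt\gamma\,\boldsymbol\Delta^\intercal\mathbf g'+W,\qquad W=\ln\frac{\varphi_1(\mathbf o-\sqrt\gamma\langle\mathbf b^{(i)}\rangle)}{\langle\varphi_1(\mathbf o-\sqrt\gamma\,\mathbf b^{(i)})\rangle}.$$

The denominator is the conditional density of $\mathbf o$, so $\mathbb Ee^W=1$ and $\mathbb EW_+\le1$. By the I-MMSE relation, $\mathbb E(\mathcal I'-\mathcal I)\ge\gamma p_i\,e_i(R+\gamma)/2$. The variance bound now yields

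$$\mathbb E\Big|\frac{\|\boldsymbol\Delta\|^2}{p_i}-e_i(R)\Big|=2\,\mathbb E\Big(e_i(R)-\frac{\|\boldsymbol\Delta\|^2}{p_i}\Big)_+\le2\big(e_i(R)-e_i(R+\gamma)\big)+\frac C{\gamma\sqrt p}.$$

For $\gamma=p^{-1/4}$, the integral of the right side over $R\in[0,K]$ is at most $Cp^{-1/4}$.

Finally, let $\boldsymbol\Delta'=\mathbf b^{(i)}-\langle\mathbf b^{(i)}\rangle$, which has the same law as $\boldsymbol\Delta$. We have $2p_iD_i=\|\boldsymbol\Delta\|^2+\|\boldsymbol\Delta'\|^2-2\boldsymbol\Delta^\intercal\boldsymbol\Delta'$. The derivative of the total MMSE is minus the mean squared Frobenius norm of the posterior covariance [26], that is,

$$\mathbb E\langle(\boldsymbol\Delta^\intercal\boldsymbol\Delta')^2\rangle=-p_i\,\partial_Re_i.$$

This integrates to at most $Cp$. Hence $\int_0^K\mathbb E\langle|D_i-e_i|\rangle\,dR\le Cp^{-1/4}$, and the lemma follows because $D_i$ is bounded. ∎

## Appendix C. Proof of Lemma 4.3

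Keep only the first $n$ samples. Let $s$ be the allowed sparsity if $q=0$ or in Theorem 2.2, and let $s=\min(\lfloor n/2\rfloor,p)$ if $q>0$. Let $\tilde{\boldsymbol\beta}$ be a least-squares estimator among the $s$-sparse vectors.

Fix $\boldsymbol\beta\in\Theta_p$, and let $\boldsymbol\beta_{\rm r}$ be what remains after deleting its $s$ largest entries. This vector is zero in the sparse cases, and its entries are at most $(\varepsilon p/s)^{1/q}\le C$ if $q>0$. Comparing $\tilde{\boldsymbol\beta}$ with $\boldsymbol\beta-\boldsymbol\beta_{\rm r}$ gives

$$p^{-1/2}\|\boldsymbol\Phi(\tilde{\boldsymbol\beta}-\boldsymbol\beta)\|\le2\sigma\|\mathbf Z\|+p^{-1/2}\|\boldsymbol\Phi\boldsymbol\beta_{\rm r}\|.$$

The right side has $L^8$ norm at most $C\sqrt n$.

The error $\tilde{\boldsymbol\beta}-\boldsymbol\beta$ lies in a subspace spanned by $\boldsymbol\beta$ and $s$ coordinate vectors. There are $\binom ps\le e^{Cn}$ such subspaces. Each has dimension at most $(1-a)n$ for a fixed $a\in(0,1)$. Let $\kappa$ be the minimum of $\|\boldsymbol\Phi\mathbf v\|/\sqrt n$ over their unit vectors. By Cauchy–Schwarz it suffices to prove $\mathbb E\kappa^{-8}\le C$.

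For a unit vector $\mathbf v$, the vector $\boldsymbol\Phi\mathbf v$ is Gaussian with covariance between $\frac14\mathbf I$ and $\bar\delta\mathbf I$. So for $t>0$ and large $K$,

$$\mathbb P(\|\boldsymbol\Phi\mathbf v\|\le2t\sqrt n)\le(Ct)^n,\qquad \mathbb P(\|\boldsymbol\Phi\mathbf v\|\ge K\sqrt n/2)\le e^{-K^2n/C}.$$

In each subspace, use a $\frac12$-net of the sphere to bound the operator norm by $K\sqrt n$, and then a $(t/K)$-net to bound the minimum. With $K=t^{-a}$ and $t$ small,

$$\mathbb P(\kappa\le t)\le e^{Cn}\Big[5^ne^{-t^{-2a}n/C}+\big(3t^{-1-a}\big)^{(1-a)n}(Ct)^n\Big]\le\big(Ct^{a^2}\big)^n .$$

This is at most $t^{a^2n/2}$ for all $t$ below a constant. Hence $\mathbb E\kappa^{-8}\le C$ for large $n$, uniformly in $\boldsymbol\beta$. ∎

## Appendix D. The minimax theorem

Let $\bar{\mathcal R}\le\mathcal R_p$ be the supremum of the Bayes risks of finitely supported priors on $\Theta_p$. Take finite sets $F_n$ increasing to a dense subset of $\Theta_p$. The minimax theorem for a finite parameter set gives estimators with risk at most $\bar{\mathcal R}+1/n$ on $F_n$.

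These estimators are bounded in $L^2$ under the law of the data at any fixed point of $F_1$. By Mazur's lemma, some sequence of convex combinations of their tails converges almost surely. It does so under every $\boldsymbol\beta$, since the laws are equivalent.

By convexity and Fatou's lemma, the limit has risk at most $\bar{\mathcal R}$ on $\bigcup_nF_n$. The likelihood is continuous in $\boldsymbol\beta$, so Fatou's lemma extends this bound to $\Theta_p$. Thus $\mathcal R_p=\bar{\mathcal R}$. ∎
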